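\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Cons}[equation]{Construction}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Spec}{Spec}
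\newcommand{\Rperm}{\Rep_{\mathrm{perm}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tH}{\widehat{\mathrm{H}}}
\newcommand{\ps}[1]{[\![#1]\!]}

\begin{document}

\title{Permutation modules over regular ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that permutation modules generate all representations of a finite group, or of a compact Lie group, over any commutative ring spectrum whose homotopy ring is even and regular noetherian. For Lubin--Tate theory this answers a question of Mathew and Treumann, at all primes and heights. Besides the singularity of cohomology, ring spectra carry a second obstruction to generation. We eliminate it by means of multiplicative norms.
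\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Throughout, $R$ is an $\mathbb{E}_\infty$-ring spectrum. The group $G$ is finite unless stated otherwise.}

\medbreak

A representation of $G$ over $R$ is a perfect $R$-module with a homotopy-coherent action of~$G$, that is, an object of
\[
\Rep(G;R)=\Fun(BG,\Perf(R)).
\]
The accessible representations are the \emph{permutation modules} $R[G/H]=R\otimes\Sigma^\infty_+G/H$, because maps between them are computed by the $R$-cohomology of classifying spaces. They generate a thick subcategory
\begin{equation}\label{eq:perm}
\Rperm(G;R)=\thick\{R[G/H]\mid H\le G\}\ \subseteq\ \Rep(G;R).
\end{equation}
For an ordinary noetherian ring, Balmer and Gallauer~\cite{BG} showed that the only obstruction to belonging to this subcategory is the singularity of group cohomology. In particular, \eqref{eq:perm} is an equality over ordinary regular rings. That fact goes back to Rouquier for fields, to Mathew~\cite[Theorem~A.4]{Tr} in finite Krull dimension, and to~\cite{BGres} in general.

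Mathew asked about~\eqref{eq:perm} for ring spectra in the appendix to Treumann's article~\cite{Tr}, where he treated the group $C_p$ over $p$-complete $K$-theory. The case of Lubin--Tate theory is recorded as open by Barthel, Castellana, Heard, Naumann and Pol~\cite{BCHNP}. Their classification of tensor ideals therefore applies only to the left-hand side of~\eqref{eq:perm}. Our answer can be summarized as follows:
\begin{center}
Over a regular ring spectrum, \\ every representation is built from permutation modules.
\end{center}
We call $R$ \emph{regular} if $\pi_*R$ is concentrated in even degrees and is a regular noetherian ring. Examples are all Lubin--Tate theories, $KU$, $KU_p$, $ku$, $\mathit{tmf}_1(3)$, and ordinary regular rings.

\begin{Thm}[Theorem~\ref{Thm:main}]\label{Thm:intro}
Let $R$ be regular and let $G$ be a finite group, or more generally a compact Lie group. Then $\Rep(G;R)$ is generated, as a thick subcategory, by the $R[G/A]$ with $A\le G$ closed and abelian.
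\end{Thm}

For finite $G$, it follows that $\Rep(G;R)$ is the category of perfect modules over the Borel theory of $R$ in genuine $G$-spectra. For a Lubin--Tate theory $E$ we deduce, using~\cite{BCHNP}, that the Balmer spectrum of $\Rep(G;E)$ is $\Spec E^0(BG)$. We also obtain the conjecture of~\cite[\S1.6]{Tr} for $p$-groups. Finally, Theorem~\ref{Thm:intro} descends to $ko$, $KO$ and $\mathit{tmf}_{(p)}$. See Corollaries~\ref{Cor:genuine} and~\ref{Cor:descent}.

\medbreak

To explain the difficulty, let $A$ be an abelian $p$-group. Each $a\in A$ acts as an automorphism of every representation of~$A$. Let us invert $p$ and the Euler classes of the non-trivial characters of~$A$. This kills $R[A/B]$ for $B\neq A$, so $A$ now acts trivially on everything built from permutation modules. We call a representation \emph{twisted} if $A$ still acts non-trivially on it. Treumann~\cite[\S1.10]{Tr} noticed this constraint for $K$-theory, in terms of supports. It is the only obstruction beyond the cohomological one.

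\begin{Thm}[Theorem~\ref{Thm:criterion}]\label{Thm:intro2}
Let $R$ be complex oriented. Then $M\in\Rep(G;R)$ lies in $\Rperm(G;R)$ if and only if, for every abelian subgroup $A\le G$ of prime power order, $M^{hA}$ is perfect over $R^{BT}$ for a torus $T\supseteq A$, and $\Res^G_AM$ is not twisted.
\end{Thm}

Over ordinary rings nothing is twisted, since Euler classes are torsion. Over ring spectra, twisted representations with perfect cohomology do exist (Example~\ref{Exa:twisted}). Our task is to exclude them when $R$ is regular.

We reduce this to the group $C_p$, at the cost of replacing $R$ by $R^{BT}$. A twisted representation of $C_p$ is then supported at a $p$-torsion point of the formal group of~$R$, in characteristic zero. A resolution argument shows that such a point cannot be too close to the locus where $\pi_*R/p$ is regular. This suffices for Lubin--Tate theory. In general, we apply the norm from $C_p$ to $C_{p^k}$ to produce new twisted points, which violate that bound for large~$k$. This last step is inspired by Dwork's use of Frobenius for analytic continuation, and by the valuation estimates for canonical subgroups in~\cite[Chapter~3]{Katz}.

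\medbreak

Section~\ref{sec:background} collects background. Section~\ref{sec:twist} introduces twisting and proves Theorem~\ref{Thm:intro2}. The bound on twisted points is obtained in Section~\ref{sec:points}, and norms are studied in Section~\ref{sec:norms}. Section~\ref{sec:main} proves Theorem~\ref{Thm:intro} and its corollaries.

\section{Recollections and first reductions}\label{sec:background}

\subsection*{Conventions}
We write $R^*=\pi_{-*}R$, and $\Hom^*_G(M,N)$ for graded maps in $\Rep(G;R)$. These form a module over $R^*(BG)=\End_G^*(R)$. Suspensions are often omitted from the notation for homogeneous maps. Tensor products are over~$R$, and every object of $\Rep(G;R)$ is dualizable. For a homomorphism $i$ of compact Lie groups, $i^*$ denotes restriction. If $i$ is injective, both adjoints of $i^*$ preserve perfectness of the underlying module. We write $\Ind$ for the left one and $i_*$ for the right one. We view $C_n$ as the group of $n$-th roots of unity in~$S^1$, with standard character~$L$.

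\begin{Rec}\label{Rec:orientation}
A complex orientation of $R$ provides Thom isomorphisms $R\otimes S^V\simeq\Sigma^{2\dim V}R$ in $\Rep(G;R)$ for complex representations~$V$, compatible with sums and restriction. The map $S^0\to S^V$ becomes the Euler class $e(V)\in R^*(BG)$, whose cone is $\Sigma R[S(V)]$. We have $R^*(BS^1)=R^*\ps{x}$ with $x=e(L)$. Here and below, power series over a \emph{graded} ring are finite sums of homogeneous series. The Euler class of $L^n$ is the $n$-series $[n](x)$ of the formal group law. If it is not a zero-divisor, then $R^*(BC_n)=R^*\ps{x}/[n](x)$.
\end{Rec}

\begin{Rec}\label{Rec:regular}
Let $R$ be regular. Being even, it has a complex orientation, which we fix. Finitely generated $R^*$-modules have finite projective dimension, so an $R$-module is perfect if and only if its homotopy is finitely generated. Also, $R$ is a finite product of regular ring spectra whose homotopy rings are domains.

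The ring $R^*\ps{x}$ is noetherian and its maximal homogeneous ideals contain~$x$. It is therefore regular at every homogeneous prime, hence regular. Thus $R^{BT}$ is regular for every torus~$T$. We give it the orientation induced from~$R$.
\end{Rec}

\begin{Rec}\label{Rec:central}
Let $S\subset R^*(BG)$ be a multiplicative set of homogeneous elements of even degree. The \emph{central localization} $S^{-1}\Rep(G;R)$ is the idempotent-completed Verdier quotient by the thick tensor ideal generated by the cones of the elements of~$S$. It is a stable symmetric monoidal $\infty$-category whose objects are dualizable. Graded maps between objects $M,N$ of $\Rep(G;R)$ become $S^{-1}\Hom^*_G(M,N)$; see~\cite[Theorem~3.6]{Bal}.
\end{Rec}

The next lemma is Quillen's splitting principle, as used in~\cite{MNN19}.

\begin{Lem}\label{Lem:abelian}
Let $R$ be complex oriented and $G$ a compact Lie group. Every $M\in\Rep(G;R)$ lies in the thick subcategory generated by the $\Ind_A^G\Res^G_AM$ with $A\le G$ closed abelian. If $G$ is finite, subgroups $A$ of prime power order suffice.
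\end{Lem}

\begin{proof}
As $\Ind_A^G\Res_A^GM\simeq M\otimes R[G/A]$, we may assume $M=R$. Let $F$ be the flag manifold of a faithful unitary representation. It is a finite $G$-complex with abelian stabilizers. By the projective bundle theorem, $R^F$ is a sum of suspensions of $R$ in $\Rep(G;R)$. Hence $R$ is a retract of $R[F]$, which proves the first claim.

For $A$ finite abelian with Sylow subgroups $A_p$, the composite $R\to R[A/A_p]\to R$ of transfer and projection is multiplication by $[A:A_p]$ on underlying modules. These indices are coprime, so some linear combination of the composites is an equivalence. Thus $R$ is a retract of $\bigoplus_pR[A/A_p]$ in $\Rep(A;R)$.
\end{proof}

We also need a form of Koszul duality for tori; compare~\cite[\S7]{MNN17}.

\begin{Lem}\label{Lem:torus}
Let $R$ be complex oriented and $T$ a torus.
\begin{enumerate}[\rm(a)]
\item An object $X\in\Rep(T;R)$ lies in $\thick(R)$ if and only if $X^{hT}$ is a perfect $R^{BT}$-module. This holds for $R[T/B]$ and its dual, for every closed $B\le T$.
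\item If $R$ is regular then $\Rep(T;R)=\thick(R)\simeq\Perf(R^{BT})$. Hence for every compact Lie group $H$ there is a tensor equivalence
\[
\Rep(T\times H;R)\simeq\Rep(H;R^{BT}).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(a) The $T$-space $T/B$ is a product of unit circles of characters, so $R[T/B]$ and its dual lie in $\thick(R)$. Taking $B=1$, we see that the underlying module $(X\otimes R^T)^{hT}$ of $X$ is built from $X^{hT}$. So $(-)^{hT}\colon\Fun(BT,\Mod(R))\to\Mod(R^{BT})$ is conservative. Its symmetric monoidal left adjoint identifies $\Perf(R^{BT})$ with $\thick(R)$. If $X^{hT}$ is perfect, the counit at $X$ becomes an equivalence under $(-)^{hT}$, hence is one.

(b) By induction and Recollection~\ref{Rec:regular}, we may assume $T=S^1$. We must show that $W=\pi_*X^{hT}$ is finitely generated over $R^*\ps{x}$. Since $X^{hT}/x\simeq X$, the module $W/xW$ is finitely generated. Choose a finitely generated graded submodule $W_0$ with $W=W_0+xW$.

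The class $x$ is null on underlying modules, so the tower of multiplications by $x$ on $X^{hT}$ has zero limit. By the Milnor sequence, $\lim$ and $\lim^1$ of the tower $(W,x)$ vanish. The same applies to $R^*\ps{x}$, so $\lim^1(W_0,x)=0$ by right exactness. Therefore $\lim(W/W_0,x)=0$. As $x$ is surjective on $W/W_0$, we get $W=W_0$.
\end{proof}

\begin{Rem}\label{Rem:fg}
For $R$ regular and $i\colon C_n\to S^1$ the inclusion, apply part~(b) to $i_*(M^\vee\otimes N)$. It shows that $\Hom^*_{C_n}(M,N)$ is finitely generated over $R^*\ps{x}$.
\end{Rem}

\section{Twisting}\label{sec:twist}

In this section $R$ is complex oriented. No finiteness is assumed of~$R^*$.

\begin{Cons}\label{Cons:action}
Let $A$ be a compact abelian Lie group and $a\in A$. Restriction along $\Z\times A\to A$, $(n,b)\mapsto a^nb$, equips every $M\in\Rep(A;R)$ with a natural automorphism~$a_M$. It is compatible with tensor products and restriction, and up to homotopy it only depends on the component of~$a$.

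For $A$ finite, this makes the homotopy category of $\Rep(A;R)$, and of each of its Verdier quotients, linear over $\Z[A]$. In a central localization where $|A|$ is invertible, each subgroup $B$ gives an idempotent $\varepsilon_B=|B|^{-1}\sum_{b\in B}b$ and natural summands $\varepsilon_BM$ of~$M$. In particular, the objects on which $A$ acts trivially then form a thick subcategory, which contains the unit.
\end{Cons}

Comparison with a torus is also the theme of~\cite{Mtorus}. We use it in the following form.

\begin{Lem}\label{Lem:Koszul}
Let $i\colon A\to A'$ embed a finite group in a compact abelian Lie group, with $A'/A$ connected. Let $B$ be the kernel of $A\to\pi_0A'$, and let $M\in\Rep(A;R)$.
\begin{enumerate}[\rm(a)]
\item In any Verdier quotient where all $b-1$, for $b\in B$, are nilpotent on $M$, we have $M\in\thick(i^*i_*M)$.
\item In any central localization where $|A|$ is invertible, $\varepsilon_BM$ is a summand of $i^*i_*M$.
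\end{enumerate}
\end{Lem}

\begin{proof}
The fibre of $BA\to BA'$ is the torus $A'/A\simeq B\Z^r$. The images $b_1,\dots,b_r\in A$ of a basis of $\Z^r$ generate~$B$. Since $BA\to BA'$ is a map of abelian group objects, we have $BA\times_{BA'}BA\simeq B\Z^r\times BA$, the two projections becoming the projection and the action map. By base change, $i^*i_*M\simeq M^{h\Z^r}$. In other words, $i^*i_*M=M_r$, where $M_0=M$ and $M_j$ is the fibre of $b_j-1$ on $M_{j-1}$.

In~(a), nilpotence passes to all objects of $\thick(M)$, and an object always lies in the thick subcategory generated by the fibre of a nilpotent endomorphism. So $M_{j-1}\in\thick(M_j)$. In~(b), the maps $b_j-1$ vanish on $\varepsilon_BM$, so this summand persists in every~$M_j$.
\end{proof}

\begin{Def}\label{Def:twisted}
Let $A$ be a finite abelian $p$-group, and let $e_A\in R^*(BA)$ be the Euler class of the sum of its non-trivial characters. We say that $M\in\Rep(A;R)$ is \emph{twisted} if $A$ acts non-trivially on $M$ in $\Rep(A;R)[1/pe_A]$. We say that $M$ has \emph{perfect cohomology} if $M^{hA}$ is a perfect $R^{BT}$-module for some embedding $i\colon A\to T$ in a torus. By Lemma~\ref{Lem:torus}, this means $i_*M\in\thick(R)$.
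\end{Def}

Note that $e_A$ restricts to zero on proper subgroups. It therefore acts as zero on objects induced from them.

\begin{Thm}\label{Thm:criterion}
For $M\in\Rep(G;R)$, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $M$ belongs to $\Rperm(G;R)$.
\item For every abelian subgroup $A\le G$ of prime power order, $\Res^G_AM$ has perfect cohomology and is not twisted.
\end{enumerate}
\end{Thm}

\begin{proof}
(i)$\Rightarrow$(ii). Restriction preserves $\Rperm$. For a fixed $i\colon A\to T$, both conditions define thick subcategories, so it suffices to test them on $R[A/B]$. The object $i_*R[A/B]$ is dual to $R[T/B]$, hence lies in $\thick(R)$. If $B\ne A$ then $e_A$ kills $R[A/B]$, and if $B=A$ then $A$ acts trivially on it.

(ii)$\Rightarrow$(i). By Lemma~\ref{Lem:abelian}, we may assume that $G=A$ is an abelian $p$-group. We argue by induction on $|A|$, in the quotient $\Rep(A;R)/\Rperm(A;R)$. There $M\otimes R[A/B]=0$ for all $B\ne A$, by induction. Hence $M\otimes R[S(V)]=0$ whenever $V^A=0$, so $e_A$ is invertible on~$M$. As $M$ is not twisted, each $a_M-1$ is then killed by a power of~$p$. Since $(a-1)^{|A|}\in p\Z[A]$, each $a_M-1$ is nilpotent. Lemma~\ref{Lem:Koszul}\,(a) gives $M\in\thick(i^*i_*M)\subseteq\thick(R)=0$.
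\end{proof}

\begin{Rem}
If $R$ is an ordinary ring and $A\neq1$, then $|A|\,e_A=0$ and nothing is twisted. Theorem~\ref{Thm:criterion} is then a variant of the main result of~\cite{BG}. For ring spectra, the second condition cannot be dropped.
\end{Rem}

\begin{Exa}\label{Exa:twisted}
Let $R=KU_p[C_p]$, so that $R^0=\Z_p[z]/(z^p-1)$. Let $R_z\in\Rep(C_p;R)$ be the invertible object $R$ on which the generator $g$ acts by~$z$; a similar object serves as a counterexample in~\cite[\S3]{BG}. Let $M$ be the cone of $\phi=1+z+\dots+z^{p-1}$ on~$R_z$. After inverting $pe_{C_p}$, the ring $\End^0(R_z)$ becomes $\mathbb{Q}_p(\zeta_p)[z]/(z^p-1)$. Its factor where $\phi=0$ is non-zero, so $M$ is twisted.

Now let $i\colon C_p\to S^1$. The fibre $i^*i_*M$ of $g-1$ on $M$ is killed by a power of $p$, because $p\in(\phi,z-1)$. As $x^p\in p\,KU^*(BC_p)$, it is also killed by a power of~$x$. By adjunction $x$ is nilpotent on $i_*M$. Thus $i_*M\in\thick(i_*M\otimes R[S^1])\subseteq\thick(R[S^1])\subseteq\thick(R)$. So $M$ has perfect cohomology, although it is not in $\Rperm(C_p;R)$.
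\end{Exa}

The next lemma moves twisting from an arbitrary abelian $p$-group to $C_p$.

\begin{Lem}\label{Lem:order-p}
Let $\rho\colon A\to T$ embed a finite abelian $p$-group in a torus. Let $\cT$ be a central localization of $\Rep(A;R)$ in which $p$ is invertible, and suppose that $A$ acts non-trivially on some object of~$\cT$. Then there are a surjection $\chi\colon A\to C_p$ and an object $X\in\Rep(T\times C_p;R)$ such that $A$ acts non-trivially on $(\rho,\chi)^*X$ in~$\cT$.
\end{Lem}

\begin{proof}
Let $\zeta$ be a primitive $|A|$-th root of unity. Extend scalars in the homotopy category of $\cT$ from $\Z[1/p]$ to $\Z[1/p,\zeta]$, and split idempotents. We obtain an additive tensor category with duals, in which every object is a sum of eigenobjects for~$A$. Since the extension is faithful, there is an eigenobject $Z\neq0$ with character $\chi_0\neq1$.

As $Z$ is a retract of $Z\otimes Z^\vee\otimes Z$, all tensor powers $Z^{\otimes m}$ are non-zero. Choose $m$ such that $\chi=\chi_0^m$ has order~$p$, and let $B=\ker\chi$. The object $Z^{\otimes m}$ is a summand of the image of some $M\in\Rep(A;R)$. Hence $A$ acts non-trivially on $\varepsilon_BM$ in~$\cT$. Apply Lemma~\ref{Lem:Koszul}\,(b) to $i=(\rho,\chi)$ and take $X=i_*M$.
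\end{proof}

\section{Twisted points}\label{sec:points}

In this section and the next, $R$ is regular, $R^*$ is a domain in which the prime $p$ is non-zero, and $G=C_p=\langle g\rangle$.

\begin{Rec}\label{Rec:points}
Let $O$ be a complete regular local ring of residue characteristic~$p$, with $p\neq0$ in $O$, equipped with a formal group law. Write $[p](x)=x\,w(x)$. Then
\begin{equation}\label{eq:w}
w(x)\equiv p\,u(x)+v_1x^{p-1}\pmod{x^p},
\end{equation}
where $v_1$ is the coefficient of $x^p$ in $[p](x)$ and $u$ is a polynomial with $u(0)=1$. Put $w_k=w([p^{k-1}](x))$, so that $w_1=w$, $w_k(0)=p$ and $[p^k](x)=[p^{k-1}](x)\,w_k$.

By a \emph{point of order $p^k$} we mean a prime $\fq\subset O\ps{x}$ such that $w_k\in\fq$, $p\notin\fq$ and $\dim O\ps{x}/\fq=1$. Then $[p^{k-1}](x)\notin\fq$. The normalization of $O\ps{x}/\fq$ is a complete discrete valuation ring. We write $\nu_\fq\colon O\ps{x}\to[0,\infty]$ for the resulting valuation, normalized by $\nu_\fq(p)=1$.

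For an element $\xi$ of positive valuation in such a valuation ring, \eqref{eq:w} gives
\begin{gather}
\nu([p](\xi))\ \ge\ \min\{\,1+\nu(\xi),\ \nu(v_1)+p\,\nu(\xi),\ (p+1)\,\nu(\xi)\,\},\label{eq:growth}\\
w(\xi)=0\quad\Longrightarrow\quad\nu(\xi)\le 1/(p-1).\label{eq:root}
\end{gather}
\end{Rec}

\begin{Def}\label{Def:point}
Let $\fm\subset R^*$ be a homogeneous prime containing~$p$. Forget the grading and let $O$ be the completion of the local ring $R^*_\fm$. Then $O\ps{x}$ is the completed local ring of $R^*\ps{x}$ at $(\fm,x)$. For a point $\fq$ of order $p^k$, let $\cT(\fq)$ be the central localization of $\Rep(C_{p^k};R)$ at the homogeneous elements of $R^*\ps{x}$ not in~$\fq$. We call $\fq$ \emph{twisted} if $C_{p^k}$ acts non-trivially on some object of $\cT(\fq)$.
\end{Def}

Both $p$ and $[p^{k-1}](x)$ are invertible in $\cT(\fq)$. In particular, objects induced from proper subgroups vanish there.

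\begin{Lem}\label{Lem:exists-point}
If some $M\in\Rep(G;R)$ is twisted, then for some $\fm$ there is a twisted point of order~$p$.
\end{Lem}

\begin{proof}
Since $x$ divides $e_G$, the annihilator of $g_M-1$ in $R^*\ps{x}$ contains no power of~$px$. So it lies in a homogeneous prime $\mathfrak{r}$ with $px\notin\mathfrak{r}$. As $xw\in\mathfrak{r}$, we have $w\in\mathfrak{r}$. A maximal homogeneous ideal above $\mathfrak{r}$ contains $x$, hence $p$, so it has the form $(\fm,x)$. By faithful flatness, $\mathfrak{r}$ lifts to a prime of $O\ps{x}$. Enlarge this lift to a prime $\fq$ which is maximal among those not containing~$p$. Then $\fq$ is a point of order $p$ which contains the annihilator of $g_M-1$.
\end{proof}

We now fix $\fm$ and $O$. We shall bound twisted points by lifting an algebraic resolution to spectra. Here is the algebraic half. A \emph{lattice} is an $OG$-module which is finite free over~$O$. We write $I_O$ for the augmentation ideal and $\tH^*$ for the Tate cohomology of~$G$.

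\begin{Lem}\label{Lem:lattices}
Let $f\in O$ be such that $(O/p)[1/f]$ is regular. There are integers $d\ge0$ and $N\ge1$ with the following property. Suppose given exact sequences of lattices
\[
0\to L_{i+1}\to F_i\to L_i\to0\qquad(0\le i\le d),
\]
where each $F_i$ is a sum of copies of $O$, $I_O$ and $OG$, and each $\tH^*F_i\to\tH^*L_i$ is surjective. Then $f^N$ kills the class $\delta\in\Ext^1_{OG}(L_d,L_{d+1})$ of the last sequence.
\end{Lem}

\begin{proof}
We work in $\cD=\mathrm{D}^{\mathrm{b}}(OG)/\mathrm{D}^{\mathrm{perf}}(OG)$, which is the stable category of lattices~\cite{Buch}. For lattices we have $\Hom_\cD(O,L[s])=\tH^sL$ and $\Hom_\cD(L,L'[1])=\Ext^1_{OG}(L,L')$.

Since $p$ acts as zero on $\cD$, a lattice $L$ is a summand of $L/pL$ in~$\cD$. The powers of $g-1$ filter $L/pL$ in $p$ steps, by modules with trivial action. Each of these has an $O$-free resolution with at most $\dim O+1$ terms. So $L$ is a summand of an iterated extension of $\ell=p(\dim O+1)$ objects, each a sum of shifts of~$O$. By the ghost lemma, every endomorphism $\theta$ of $L$ with $\tH^*\theta=0$ satisfies $\theta^\ell=0$ in~$\cD$.

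Iyengar and Takahashi~\cite[Theorem~5.3]{IT} prove that, for an equicharacteristic excellent local ring of dimension $n$, the common annihilator of $\Ext^{2n+1}$ on finitely generated modules defines the singular locus. Apply this to $\bar O=O/p$ and put $d=2\dim\bar O$. We get $a\ge1$ such that $f^a$ kills $\Ext^{d+1}_{\bar O}$ on finitely generated modules.

The sequences $0\to\tH^sL_{i+1}\to\tH^sF_i\to\tH^sL_i\to0$ are exact, with $\bar O$-free middle term. So $f^a$ kills the class of the one with $i=d$. Writing $\iota\colon L_{d+1}\to F_d$, we obtain $r\colon\tH^sF_d\to\tH^sL_{d+1}$ with $r\iota=f^a$, for $s=0,1$. In $\cD$, the object $F_d$ is a sum of copies of $O$ and $O[-1]$, so $r$ comes from a morphism $F_d\to L_{d+1}$. By periodicity, $\theta=f^a-r\iota$ vanishes on all of $\tH^*L_{d+1}$. Since $\iota[1]\circ\delta=0$, we conclude that $f^{a\ell}\delta=\theta^\ell[1]\circ\delta=0$.
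\end{proof}

\begin{Cons}\label{Cons:B}
Let $I$ be the fibre of $R[G]\to R$. Consider the factorization $R[G]\to R[S(L)]\to R$. The first map has fibre $R[G]$, by the cell structure of the circle, and the second has fibre $\Sigma R$, by the Thom isomorphism. The octahedral axiom gives the second of the two fibre sequences
\begin{equation}\label{eq:periodic}
I\to R[G]\to R\qquad\textrm{and}\qquad R\to R[G]\to I.
\end{equation}
Both are short exact on homotopy groups, by evenness. Let $\cB$ be the class of finite sums of suspensions of $R$, $I$ and $R[G]$. We call $Y\in\Rep(G;R)$ \emph{full} if
\[
\Hom^*_G(B,Y)\to\Hom^*_{R^*G}(\pi_*B,\pi_*Y)
\]
is surjective for all $B\in\cB$.
\end{Cons}

\begin{Lem}\label{Lem:full}
Every $M\in\Rep(G;R)$ fits in a fibre sequence $Y\to F\xrightarrow{\varphi}M$ such that $F\in\cB$, every map from an object of $\cB$ to $M$ lifts to~$F$, and $Y$ is full.
\end{Lem}

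\begin{proof}
We first check that the objects of $\cB$ are full. Maps from and to $R[G]$ are realizable, because $R[G]$ is both induced and coinduced, and the objects of $\cB$ are $R$-free. The $R^*G$-modules $\pi_*R$ and $\pi_*I$ are cyclic, so their endomorphisms are realized by $R^*$ and~$g$. There are no non-zero maps between them in either direction, since $p$ is not a zero-divisor.

By Remark~\ref{Rem:fg}, the modules $\Hom^*_G(B,M)$ for $B=R,I,R[G]$ have finitely many generators over $R^*\ps{x}$. Their sum is a map $\varphi\colon F\to M$ with the lifting property. It is surjective on homotopy, so its fibre $Y$ satisfies $\pi_*Y\subseteq\pi_*F$.

Given $B\in\cB$ and $\alpha\colon\pi_*B\to\pi_*Y$, choose $\beta\colon B\to F$ inducing~$\alpha$. By~\eqref{eq:periodic}, there is a cofibre sequence $P\to B\xrightarrow{\partial}B'$ where $P$ is a sum of suspensions of $R[G]$, $B'\in\cB$ and $\pi_*\partial=0$. The map $\varphi\beta$ is zero on homotopy, hence vanishes on~$P$. It therefore factors through $\partial$, and by the lifting property $\varphi\beta=\varphi\gamma\partial$ for some $\gamma\colon B'\to F$. Now $\beta-\gamma\partial$ lifts to $Y$ and induces~$\alpha$.
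\end{proof}

The important feature of the next bound is that the constant does not depend on the representation which witnesses the twisting.

\begin{Prop}\label{Prop:bound}
Let $f\in R^*$ be homogeneous, with $(O/p)[1/f]$ regular. There is a constant $C>0$ such that every twisted point $\fq$ of order $p$ satisfies
\[
\nu_\fq(x)\le C\,\nu_\fq(f).
\]
\end{Prop}

\begin{proof}
Take $d$ and $N$ from Lemma~\ref{Lem:lattices}. We show that $C=2N$ works. Choose $M\in\Rep(G;R)$ with $g_M\neq1$ in $\cT(\fq)$. Starting from $M_0=M$, iterate Lemma~\ref{Lem:full} to get exact triangles
\[
M_{i+1}\xrightarrow{\ \iota\ }F_i\to M_i\xrightarrow{\ \delta_i\ }\Sigma M_{i+1}.
\]
No $\delta_i$ vanishes in $\cT(\fq)$. Otherwise $M$ would lie in $\thick(R,R[G])=\thick(R)$ there, and $g$ would act trivially on it.

The $R^*$-modules $\pi_*M_i$ are syzygies of $\pi_*M$, so they are projective from some index $i_0\ge1$ on. For $i\ge1$ the object $M_i$ is full, hence every $R^*G$-linear map $\pi_*B\to\pi_*M_i$ with $B\in\cB$ lifts to $\pi_*F_i$. Taking $B=R$ and $B=I$ shows that $\pi_*F_i\to\pi_*M_i$ is surjective on $\tH^0$ and $\tH^1$, hence on~$\tH^*$. So Lemma~\ref{Lem:lattices} applies after tensoring with~$O$, starting at the index~$i_0$.

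Put $i=i_0+d$ and $Y=M_{i+1}$. By faithful flatness of $O$ over $R^*_\fm$, there is a homogeneous $s\notin\fm$ such that $j=sf^N$ kills the class of
\[
0\to\pi_*Y\to\pi_*F_i\to\pi_*M_i\to0.
\]
Thus multiplication by $j$ on $\pi_*Y$ extends to $\pi_*F_i$. As $Y$ is full, this extension is induced by a map $r\colon F_i\to Y$.

The endomorphism $\theta=j-r\iota$ of $Y$ is zero on homotopy. Since $\pi_*Y$ is $R^*$-projective, the underlying map of $R$-modules is null. So $\theta$ kills every map from an induced object to~$Y$. Now $Y\otimes R[S(L)]$ is an extension of two induced objects, so $\theta^2$ kills the map $Y\otimes R[S(L)]\to Y$. This means that $\theta^2\in x\End^*_G(Y)$. Since $j\delta_i=\theta\delta_i$, we find
\[
j^{2n}\delta_i\in x^n\Hom_G^*(M_i,Y)\qquad\textrm{for all }n\ge0.
\]
By Remark~\ref{Rem:fg} and the Artin--Rees lemma, there is $n_0$ such that $j^{2n}\delta_i\in x^{n-n_0}R^*\ps{x}\,\delta_i$ for $n\ge n_0$. The annihilator of $\delta_i$ is contained in~$\fq$. Hence $2nN\nu_\fq(f)\ge(n-n_0)\nu_\fq(x)$. Let $n$ tend to infinity.
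\end{proof}

\begin{Rem}\label{Rem:unramified}
If $R^*/p$ is regular, we can take $f=1$, and there are no twisted points of order~$p$. This hypothesis passes to $R^{BT}$ and holds for Lubin--Tate theory and for $K$-theory. For those examples, the next section is not needed.
\end{Rem}

\section{Norms}\label{sec:norms}

We keep the notation of Section~\ref{sec:points}. Our goal is to lift a twisted point of order $p$ to twisted points of all orders~$p^k$.

\begin{Rec}\label{Rec:norm}
Let $H$ be a subgroup of index $q>1$ in $\Gamma=C_{p^k}$. Tensoring over the fibres of the covering $BH\to B\Gamma$ defines the \emph{norm}
\[
\mathrm{N}\colon\Rep(H;R)\to\Rep(\Gamma;R),\qquad X\mapsto\textstyle\bigotimes_{\Gamma/H}X.
\]
It is symmetric monoidal, compatible with base change of coverings, and sends $R\otimes S^V$ to $R\otimes S^{\Ind V}$. A cofibre sequence $X\to Y\to Z$ induces a finite filtration on $\mathrm{N}Y$, with first layer $\mathrm{N}X$ and last layer $\mathrm{N}Z$. The other layers are sums indexed by proper non-empty subsets of $\Gamma/H$, so they are sums of objects induced from proper subgroups. Likewise, for parallel maps $a$ and $b$, the difference $\mathrm{N}(a+b)-\mathrm{N}(a)-\mathrm{N}(b)$ factors through such a sum. See~\cite[Appendix~A]{HHR} and~\cite[\S III.1]{NS}.

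For $h\in H$ we have $\mathrm{N}(h_X)=h_{\mathrm{N}X}$. This follows by base change, since the covering is equivariant for the action of $B\Z$ defined by~$h$.
\end{Rec}

\begin{Cons}\label{Cons:psi}
An element $a\in R^{2m}(BH)$ is a map $R\to\Sigma^{2m}R$. Using the Thom isomorphism for $\mathbb{C}[\Gamma/H]$, its norm is an element of $R^{2mq}(B\Gamma)$. This operation is multiplicative. Its failure to be additive is killed by $[p^{k-1}](x)$, hence is a multiple of $w_k$, because $R^*\ps{x}$ is a domain. Taking $(H,\Gamma)=(1,C_p)$, and $(H,\Gamma)=(C_p,C_{p^k})$ for $k\ge2$, we obtain ring homomorphisms
\[
P\colon R^*\to R^*\ps{x}/w\qquad\textrm{and}\qquad\psi_k\colon R^*\ps{x}/[p](x)\to R^*\ps{x}/w_k,
\]
which take homogeneous elements to homogeneous elements.
\end{Cons}

\begin{Lem}\label{Lem:Frobenius}
These maps extend to local homomorphisms
\[
P\colon O\to O\ps{x}/w\qquad\textrm{and}\qquad\psi_k\colon O\ps{x}/w\to O\ps{x}/w_k
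\]
which satisfy, with $q=p^{k-1}$,
\begin{equation}\label{eq:Frob}
P(a)\equiv a^p\bmod x^{p-1},\qquad\psi_k(a)\equiv a^q\bmod x,\qquad\psi_k(x)=\mathrm{unit}\cdot x^q.
\end{equation}
For every prime $\fp\ni p$ of $O$, they extend further, with the same properties, to the completed local ring $\widehat{O}_\fp$ in place of~$O$.
\end{Lem}

\begin{proof}
Note that $(w,x^{p-1})=(p,x^{p-1})$ and $(w_k,x)=(p,x)$. We first check the congruences over~$R^*$. Modulo $x$ they hold because the underlying map of a norm is a tensor power. The class $\mathrm{N}(a)\in R^*(BC_p)$ is restricted from the symmetric group, so it is invariant under $x\mapsto[r](x)$ for $r$ a primitive root modulo~$p$. This substitution multiplies a lowest non-constant term $cx^i$ by~$r^i$. Hence an invariant element of $(R^*/p)[x]/x^{p-1}$ is constant, which proves the first congruence.

The norm of $S^0\to S^L$ is $S^0\to S^{\Ind L}$, and the norm of a Thom isomorphism is an equivalence. So $\psi_k(x)$ is a unit times $e(\Ind L)$. The latter is a product of $q$ factors $[i](x)$ with $i\equiv1\bmod p$, and each factor is a unit times $x$ in $O\ps{x}$. As $x$ is not a zero-divisor in $O\ps{x}/w_k$, it follows that $\psi_k(w)=0$ there.

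By the congruences, the preimages of the maximal ideals of $O\ps{x}/w$ and $O\ps{x}/w_k$ under $P$ and $\psi_k$ are $\fm$ and $(\fm,x)$. So the maps extend to the completed local rings. The congruences are equalities of local homomorphisms, and persist by continuity. The same argument passes from $O$ to~$\widehat{O}_\fp$.
\end{proof}

The next three lemmas use only~\eqref{eq:Frob} and the regularity of~$O$.

\begin{Lem}\label{Lem:ordinary}
The ring $(O/p)[1/v_1]$ is regular.
\end{Lem}

\begin{proof}
Replacing $O$ by $\widehat{O}_\fp$, with maximal ideal $\mathfrak{n}$, it suffices to show that $p\in\mathfrak{n}^2$ implies $v_1\in\mathfrak{n}$. Write $p=\sum a_ib_i$ with $a_i,b_i\in\mathfrak{n}$. Applying $P$ gives an equation
\[
p-\sum_i(a_i^p+x^{p-1}\alpha_i)(b_i^p+x^{p-1}\beta_i)=w\,c
\]
with $\alpha_i,\beta_i,c\in O\ps{x}$. Set $x=0$. By the multinomial theorem $\sum(a_ib_i)^p\in p\,\mathfrak{n}$, so $c(0)$ is a unit. Now reduce the equation modulo~$\mathfrak{n}$. We find that $x^{2p-2}$ divides $w$ modulo $\mathfrak{n}$, whence $v_1\in\mathfrak{n}$.
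\end{proof}

\begin{Lem}\label{Lem:DVR}
Let $\fp\ni p$ be a prime of height one in~$O$. If $\widehat{O}_\fp\ps{x}$ has a point of order~$p$, then $v_1\notin\fp$.
\end{Lem}

\begin{proof}
Replace $O$ by the discrete valuation ring $\widehat{O}_\fp$, with uniformizer~$\pi$. Then $\pi^e$ is a unit times $p$ for some~$e$, and so is $P(\pi)^e$.

Suppose that $\pi$ divides~$w$. The image of $P(\pi)$ in $(O/\pi)\ps{x}$ is then nilpotent, hence zero. By~\eqref{eq:Frob}, we get $P(\pi)=\pi^p+\pi x\alpha$ for some~$\alpha$. At a point of order $p$ this has valuation greater than $\nu(\pi)=1/e$, a contradiction.

So $\pi$ does not divide~$w$. By Weierstrass preparation, $w$ has a finite non-empty set of roots of positive valuation in an algebraic closure of the fraction field. Let $\xi$ be one of least valuation. For the same reason, there is $\eta$ of positive valuation, in a finite extension, with $[p](\eta)=\xi$. Then $w_2(\eta)=0$.

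Let $\lambda$ be $\psi_2$ followed by evaluation at~$\eta$. Its restriction to $O$ preserves units and $p$, hence preserves valuations. So $\lambda(x)$ is a root of a series with the same Newton polygon as~$w$. Since $\nu(\lambda(x))=p\,\nu(\eta)$, the choice of $\xi$ and~\eqref{eq:root} give
\[
\nu([p](\eta))\le p\,\nu(\eta)\le1.
\]
Comparing with~\eqref{eq:growth}, this is only possible if $\nu(v_1)=0$.
\end{proof}

\begin{Lem}\label{Lem:lift}
Let $\fq$ be a point of order $p$ and let $k\ge2$. There is a point $\fq'$ of order $p^k$ with $\psi_k^{-1}(\fq')=\fq$. It satisfies $\nu_{\fq'}(x)=\nu_\fq(x)/p^{k-1}$.
\end{Lem}

\begin{proof}
Let $\fd\subseteq\fq$ be a prime of $O\ps{x}$ minimal over~$w$. It contains neither $p$ nor~$x$. A prime $\fP$ minimal over $\fd+(x)$ has height two, so $\fP=(\fp,x)$ with $\fp\ni p$ of height one in~$O$. A prime of $\widehat{O}_\fp\ps{x}$ lying over $\fd$ is a point of order~$p$. By Lemmas~\ref{Lem:DVR} and~\ref{Lem:ordinary}, the element $p$ generates $\fp O_\fp$. So $(O\ps{x}/w)_\fP$ is a discrete valuation ring with uniformizer $x$, and $\fd$ is the only prime containing $w$ and strictly contained in~$\fP$.

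Let $\fd'\subset\fP$ be a prime minimal over~$w_k$. It does not contain~$x$. By~\eqref{eq:Frob}, the prime $\psi_k^{-1}(\fd')$ lies in $\fP$ and does not contain $x$, so it equals~$\fd$. We obtain a local homomorphism
\[
D=O\ps{x}/\fd\ \longrightarrow\ D'=O\ps{x}/\fd'
\]
of complete local domains of the same dimension~$n$. By~\eqref{eq:Frob}, the only prime of $D'$ over the maximal ideal of $D$ is the maximal ideal.

The Hartshorne--Lichtenbaum theorem~\cite[Theorem~8.2.1]{BS} says that, over a complete local domain of dimension $n$, local cohomology $\mathrm{H}^n_\fq$ vanishes on all modules as soon as $\dim D/\fq>0$. On the other hand, $\mathrm{H}^n$ of $D'$ with support in its maximal ideal is non-zero. So $\dim D'/\fq D'>0$. Choose a prime $\fq'\supseteq\fq D'$ with $\dim D'/\fq'=1$. Its preimage contains $\fq$ and is not maximal, so it equals~$\fq$. In particular $p\notin\fq'$.

Finally, $\nu_{\fq'}\circ\psi_k$ is non-negative on the normalization of $O\ps{x}/\fq$ and takes the value $1$ on~$p$. So it equals $\nu_\fq$. Evaluate at~$x$.
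\end{proof}

We return to representations. The residue field objects in the next proof are familiar from~\cite{DS}.

\begin{Prop}\label{Prop:transport}
In Lemma~\ref{Lem:lift}, if $\fq$ is twisted then so is~$\fq'$.
\end{Prop}

\begin{proof}
By Recollection~\ref{Rec:norm}, the norm followed by localization is an exact tensor functor $\Rep(C_p;R)\to\cT(\fq')$. It acts on $R^*\ps{x}$ through $\psi_k$, so it induces an exact tensor functor
\[
\Phi\colon\cT(\fq)\to\cT(\fq').
\]
This functor commutes with the action of $g\in C_p\le C_{p^k}$. By assumption there is $X\neq0$ in $\cT(\fq)$ on which $1+g+\dots+g^{p-1}=0$. The same relation holds on $\Phi X$. It therefore suffices to prove that $\Phi X\neq0$.

Let $\fq_0\subset R^*\ps{x}$ be the prime generated by the homogeneous elements lying in~$\fq$. The graded endomorphism ring $\Lambda$ of the unit $\unit\in\cT(\fq)$ is the homogeneous localization of $R^*\ps{x}/[p](x)$ at~$\fq_0$. By the formula for the invariant differential, the derivative $[p]'(x)$ is $p$ times a unit, so it is not in~$\fq_0$. Hence $[p](x)$ is not in the square of the maximal ideal of the local ring at $\fq_0$, and $\Lambda$ is regular. Its maximal homogeneous ideal is generated by a regular sequence of homogeneous elements $y_1,\dots,y_r\in\fq_0$.

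Put $K=\bigotimes_i\cone(y_i)$, so that $\Hom^*(\unit,K)$ is the graded residue field $\kappa$ of~$\Lambda$. As $\Hom^*(\unit,\cone(y_i))$ is even, $y_i$ acts as zero on $\cone(y_i)$. It follows that the map $K\to K\otimes K$ induced by $\unit\to K$ has a retraction. Therefore, for any object $U$, every map $\unit\to K\otimes U$ extends to~$K$, and $\Hom^*(\unit,K\otimes U)$ is a $\kappa$-vector space.

Take $U=\varepsilon_{C_p}(X\otimes X^\vee)$. By Lemmas~\ref{Lem:Koszul}\,(b) and~\ref{Lem:torus}\,(b), applied to $C_p\subset S^1$, we have $U\in\thick(\unit)$. The finitely generated $\Lambda$-module $\Hom^*(\unit,U)=\End^*(X)$ is non-zero. By Nakayama's lemma, so is $\Hom^*(\unit,K\otimes U)$. A basis of the latter gives a map from a non-empty finite sum of suspensions of $K$ to $K\otimes U$. This map is bijective on $\Hom^*(\unit,-)$, and its source and target lie in $\thick(\unit)$, so it is an equivalence. Thus a suspension of $K$ is a summand of $K\otimes X\otimes X^\vee$.

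Now $\Phi K$ is, up to suspension, the tensor product of the cones of the elements $\psi_k(y_i)\in\fq'$. These lie in the maximal homogeneous ideal of the graded local noetherian ring $\End^*_{\cT(\fq')}(\unit)$. By Nakayama's lemma $\Phi K\neq0$, and hence $\Phi X\neq0$.
\end{proof}

\section{Main result}\label{sec:main}

We first settle the group of order $p$, by confronting Proposition~\ref{Prop:bound} with Proposition~\ref{Prop:transport}.

\begin{Prop}\label{Prop:Cp}
If $R$ is regular, then $\Rep(C_p;R)=\thick(R,R[C_p])$.
\end{Prop}

\begin{proof}
By Theorem~\ref{Thm:criterion} and Lemma~\ref{Lem:torus}\,(b), we must show that no representation is twisted. We may assume that $R^*$ is a domain, and that $p\neq0$ in it, since otherwise there is nothing to prove. Suppose a twisted representation exists. Lemma~\ref{Lem:exists-point} gives a prime $\fm$ and a twisted point $\fq\subset O\ps{x}$ of order~$p$.

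Consider the regular ring spectrum $R'=R^{BS^1}$, with homotopy ring $R^*\ps{y}$. Its completed local ring at $(\fm,y)$ is $O\ps{y}$. By Lemma~\ref{Lem:ordinary}, Proposition~\ref{Prop:bound} applies to $R'$ at this prime, with $f=v_1$. Let $C$ be the resulting constant, and fix an integer $c\ge1$ with $p^c\ge C$.

Let $k>c$ and $q=p^{k-1}$. By Lemma~\ref{Lem:lift} and Proposition~\ref{Prop:transport}, there is a twisted point $\fq'$ of order $p^k$ whose valuation $\nu$ satisfies $\nu(x)=\nu_\fq(x)/q$. Define
\[
i\colon C_{p^k}\to S^1\times C_p,\qquad z\mapsto(z,z^q).
\]
All surjections $C_{p^k}\to C_p$ agree up to an automorphism of the target. So Lemma~\ref{Lem:order-p} provides
\[
X\in\Rep(S^1\times C_p;R)\simeq\Rep(C_p;R')
\]
such that $C_{p^k}$ acts non-trivially on $i^*X$ in $\cT(\fq')$.

On cohomology, $i^*$ is given by $y\mapsto x$ and $x\mapsto[q](x)$. Let $\fq''$ be the preimage of $\fq'$ under the corresponding surjection $O\ps{y,x}\to O\ps{x}$. It is a point of order $p$ for~$R'$. It is also twisted. Indeed, if a homogeneous element outside $\fq''$ killed $g_X-1$, then restricting along $i$ would show that $C_{p^k}$ acts trivially on $i^*X$ in $\cT(\fq')$.

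Put $h_j=\nu([p^j](x))$ for $0\le j\le k-1$. Proposition~\ref{Prop:bound} for $\fq''$, together with~\eqref{eq:root}, gives
\[
h_{k-1}\le p^c\,\nu(v_1)\qquad\textrm{and}\qquad h_{k-1}\le1/(p-1).
\]
By~\eqref{eq:growth}, the $h_j$ increase. So they are all at most $1/(p-1)$, and~\eqref{eq:growth} then shows that $h_{j+1}\ge p\,h_j$. For $j\le k-1-c$ we deduce that $h_j\le\nu(v_1)$ and $p\,h_j\le1$. For these $k-c$ indices, \eqref{eq:growth} improves to $h_{j+1}\ge(p+1)h_j$. Altogether,
\[
1\ \ge\ h_{k-1}\ \ge\ (p+1)^{k-c}\,p^{c-1}\,h_0\ =\ (1+1/p)^{k-c}\,\nu_\fq(x).
\]
Since $\nu_\fq(x)>0$ and $c$ does not depend on $k$, this fails for large~$k$.
\end{proof}

\begin{Thm}\label{Thm:main}
Let $R$ be an $\mathbb{E}_\infty$-ring such that $\pi_*R$ is even and regular noetherian, and let $G$ be a compact Lie group. Then
\[
\Fun(BG,\Perf(R))=\thick\{R[G/A]\mid A\le G\textrm{ closed abelian}\}.
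\]
If $G$ is finite, the abelian subgroups of prime power order suffice.
\end{Thm}

\begin{proof}
By Lemma~\ref{Lem:abelian}, we may assume that $G=A$ is abelian, and of prime power order in the finite case.

Let $A$ be a finite abelian $p$-group, with an embedding $\rho\colon A\to T$ in a torus. All representations have perfect cohomology by Lemma~\ref{Lem:torus}\,(b). Suppose that one is twisted, and let $\cT=\Rep(A;R)[1/pe_A]$. Lemma~\ref{Lem:order-p} gives a surjection $\chi\colon A\to C_p$ and an object
\[
X\in\Rep(T\times C_p;R)\simeq\Rep(C_p;R^{BT})
\]
such that $A$ acts non-trivially on $(\rho,\chi)^*X$ in~$\cT$. By Proposition~\ref{Prop:Cp} for the regular ring spectrum $R^{BT}$, we have $X\in\thick(R,R[C_p])$. Hence $(\rho,\chi)^*X$ lies in $\thick(R,R[A/\ker\chi])$. But $R[A/\ker\chi]$ vanishes in $\cT$, and $A$ acts trivially on $\thick(R)$ there. This is a contradiction. The same applies to all subgroups of $A$, so Theorem~\ref{Thm:criterion} gives $\Rep(A;R)=\Rperm(A;R)$. This settles finite groups.

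A compact abelian Lie group has the form $T\times A$ with $T$ a torus and $A$ finite. The equivalence $\Rep(T\times A;R)\simeq\Rep(A;R^{BT})$ takes $R[(T\times A)/(T\times B)]$ to $R^{BT}[A/B]$. So we conclude by the finite case for~$R^{BT}$.
\end{proof}

For $G$ finite, let $\underline{R}$ be the Borel-complete genuine $G$-spectrum associated with~$R$, and let $\Perf_G(\underline{R})$ be its category of compact modules.

\begin{Cor}\label{Cor:genuine}
Let $G$ be a finite group.
\begin{enumerate}[\rm(a)]
\item For $R$ regular, the forgetful functor $\Perf_G(\underline{R})\to\Rep(G;R)$ is a tensor equivalence.
\item For $E$ a Lubin--Tate theory, the Balmer spectrum of $\Rep(G;E)$ is $\Spec E^0(BG)$. Thick tensor ideals correspond to its specialization-closed subsets. Localizing tensor ideals of the Ind-completion correspond to its arbitrary subsets.
\item Let $G$ be a $p$-group and let $K$ be $KU_p$ or a finite unramified extension of it. Then $\Rep(G;K)$ is equivalent to the category of compact modules over the corresponding $p$-complete genuine equivariant $K$-theory, as conjectured in~\cite[\S1.6]{Tr}.
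\end{enumerate}
\end{Cor}

\begin{proof}
Compact $\underline{R}$-modules are Borel-complete, so the functor in~(a) is fully faithful. Its image is $\Rperm(G;R)$, and Theorem~\ref{Thm:main} applies. The statements in~(b) are proved for $\underline{E}$-modules in~\cite[Theorem~D]{BCHNP}, and transfer by~(a). In~(c), the genuine theory is $\underline{K}$, by the Atiyah--Segal completion theorem for $p$-groups.
\end{proof}

\begin{Cor}\label{Cor:descent}
The conclusion of Theorem~\ref{Thm:main} holds for $R$ whenever there is a map of $\mathbb{E}_\infty$-rings $R\to R'$ with $R'$ regular and $\thick(R')=\Perf(R)$ in $\Mod(R)$. In particular it holds for $ko$, for $KO$, and for $\mathit{tmf}_{(p)}$ at every prime.
\end{Cor}

\begin{proof}
Every $M\in\Rep(G;R)$ lies in $\thick(M\otimes R')$. By Theorem~\ref{Thm:main}, the object $M\otimes R'$ is built from the $R'[G/A]$, hence from the $R[G/A]$.

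For $ko$ and $KO$, take $ku$ and $KU$. By Wood's theorem, these are the cones of the nilpotent element~$\eta$. For $p\ge5$, the ring spectrum $\mathit{tmf}_{(p)}$ is regular. For $p=2$ and $p=3$, take $\mathit{tmf}_1(3)_{(2)}$ and $\mathit{tmf}_1(2)_{(3)}$. Each is the tensor product of $\mathit{tmf}_{(p)}$ with a non-zero finite complex with even cells~\cite{Mtmf}. Such a complex generates all finite $p$-local spectra, by the thick subcategory theorem~\cite{HS}.
\end{proof}

\begin{Rem}
Example~\ref{Exa:twisted} shows that regularity cannot be weakened to evenness and noetherianity, even for algebras that are finite free over $KU_p$. Noetherianity is used throughout Sections~\ref{sec:points} and~\ref{sec:norms}. We do not know whether Theorem~\ref{Thm:main} holds for $MU$, although Theorem~\ref{Thm:criterion} applies to it.
\end{Rem}

\end{document}
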